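\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE Failure of the Corona Theorem}

\smallskip

{\LARGE on Pseudoconvex Domains with Real Analytic Boundary}

\vspace{0.5in}

\textbf{ABSTRACT\bigskip}
\end{center}

\textit{For every $n\geq 4$ we construct a bounded domain in $\C^{n}$ on which the corona theorem fails, although it is defined by a plurisubharmonic polynomial and is strictly pseudoconvex at all boundary points but one. The boundary is real analytic, and hence of finite type. For a certain pair of corona data, every holomorphic solution of the B\'{e}zout equation grows like a negative power of the boundary distance. Thus the $H^{p}$ and BMO substitutes for the corona theorem, which integral kernels provide in the strictly pseudoconvex case, fail as well.}

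\bigskip

\section{Introduction}

Carleson's corona theorem [Ca62] states that if $g_{1},\dots ,g_{m}$ are bounded holomorphic functions on the unit disc with $\sum |g_{j}|\geq c>0$, then the equation
\begin{equation}
g_{1}f_{1}+\dots +g_{m}f_{m}=1  \label{bezout}
\end{equation}
has a bounded holomorphic solution. Equivalently, the disc is dense in the maximal ideal space of $H^{\infty }$. The same question can be asked on any bounded pseudoconvex domain $D\subset \C^{n}$. The Koszul complex reduces it to the Cauchy-Riemann equations, and it has long been a principal test for pointwise estimates in several variables.

On \emph{strictly} pseudoconvex domains the kernels of Henkin and Ramirez (see [Ra86]) come close to an answer. N. Varopoulos [Va77] found solutions of (\ref{bezout}) with boundary values in BMO, and the problem can be solved in the Hardy spaces $H^{p}$ for $1<p<\infty $ ([Am91], [AC94]). The existence of bounded solutions is open even for the ball. On \emph{weakly} pseudoconvex domains one has the results that come from $L^{2}$ methods. There are always solutions in $L^{2}(D)$ [Sk72]. M. Andersson [An94] solved the $H^{2}$ problem when there is a plurisubharmonic defining function, and X. Xing [Xi26] has recently treated $H^{p}$, $0<p\leq 2$, on all pseudoconvex domains with $C^{2}$ boundary.

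Pseudoconvexity alone does not give more. N. Sibony found counterexamples to the corona theorem, first with rough boundary [Si75] and then with smooth boundary in $\C^{3}$ [Si87]. J. E. Fornaess and Sibony [FS93] gave a smooth example in $\C^{2}$, and Xing [Xi26] one without $H^{p}$ solutions for any $p>2$. These smooth examples have boundary points of \emph{infinite} type. On domains of \emph{finite} type, where subelliptic estimates hold [Ca87], it was reasonable to hope for a pointwise theory like the strictly pseudoconvex one. R. M. Range [Ra12] constructed his Cauchy-Fantappi\'{e} kernel for weakly pseudoconvex domains as a step toward such a theory. Y.-H. Du [Du26] has now shown that sup-norm estimates for $\overline{\partial }$ can fail on domains with real analytic boundary. This does not decide the corona problem, whose data are very special. In fact, Du's domains are finite branched covers of the ball, and by taking products over the sheets one sees that a corona theorem for the ball would carry over to them. To our knowledge, the corona problem for domains of finite type has remained open.

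In this paper we answer it in the negative. For each $n\geq 4$ we construct a bounded domain $D=\{\rho <0\}\subset \C^{n}$ and two functions $g_{1},g_{2}\in H^{\infty }(D)$ with the following properties.

\medskip

a) \emph{$D$ is starlike, $\rho $ is a plurisubharmonic polynomial, and $d\rho \neq 0$ on $bD$. In particular, $bD$ is real analytic and of finite type.}

b) \emph{$bD$ is strictly pseudoconvex except at one point.}

c) \emph{$|g_{1}|+|g_{2}|\geq c>0$ on $D$, but $g_{1}f_{1}+g_{2}f_{2}=1$ has no bounded holomorphic solution.}

d) \emph{There is $\gamma >0$ such that every holomorphic solution satisfies $\max_{\rho \leq -\delta }|f_{1}|\geq c\,\delta ^{-\gamma }$ for all small $\delta >0$. Hence there is no solution in $L^{p}(D)$ or $H^{p}(D)$ for large $p$, and none in BMO.}

\medskip

As in Sibony's work, the idea is to force bounded holomorphic functions to extend to a common zero of $g_{1}$ and $g_{2}$. The earlier examples achieve this with building blocks of increasing complexity, which a single polynomial cannot supply. We use instead a phenomenon discovered by H. Grauert [Gr63]: the disc bundle of a flat line bundle of infinite order over a compact curve carries nonconstant plurisubharmonic functions, but only constant holomorphic ones. In section 2 we build a polynomial version of this example over a triangle of complex lines, and we join two copies of it by a seventh line. In section 3 we show that bounded holomorphic functions can hardly distinguish the centers of the two copies. In section 4 this configuration is placed in a domain, at a sequence of scales, in such a way that the two centers sweep out the two halves of a Hartogs figure. The conclusion follows in section 5 by a contour integral. The proofs use only elementary function theory.

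\section{Construction of the basic polynomial}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$ with a constant $C$ that depends only on the objects fixed in the construction. In particular, $C$ does not depend on the holomorphic function being estimated, nor on the parameters $\eps $, $l$, $j$ introduced below.

Fix $\lambda =(3+4i)/5$. Then $|\lambda |=1$ and $|1-\lambda |<1$. Since $(3+4i)^{2}\equiv 3+4i$ modulo $5$, the Gaussian integer $(3+4i)^{l}-5^{l}$ is not zero for $l\geq 1$. Therefore
\begin{equation}
|1-\lambda ^{l}|\geq 5^{-l}\quad \text{for }l=1,2,\dots  \label{dioph}
\end{equation}
Consider the Hermitian form
\begin{equation*}
H(v)=|v_{1}|^{2}+|v_{2}|^{2}+|v_{3}|^{2}+2\re (\lambda v_{1}\overline{v_{2}}+v_{1}\overline{v_{3}}+v_{2}\overline{v_{3}})
\end{equation*}
on $\C^{3}$. It is indefinite, but it has the three representations
\begin{eqnarray*}
H(v) &=&|v_{1}+v_{2}+v_{3}|^{2}+2\re [(\lambda -1)v_{1}\overline{v_{2}}] \\
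&=&|\lambda v_{1}+v_{2}+v_{3}|^{2}+2\re [(1-\lambda )v_{1}\overline{v_{3}}] \\
&=&|v_{1}+\overline{\lambda }v_{2}+v_{3}|^{2}+2\re [(1-\overline{\lambda })v_{2}\overline{v_{3}}].
\end{eqnarray*}
Consequently
\begin{equation}
H(v)\geq -2|v_{i}v_{j}|\quad \text{for each pair }i\neq j.  \label{pair}
\end{equation}
We now define
\begin{equation*}
q(x)=H(x_{1}^{4},x_{2}^{4},x_{3}^{4})+16\,|x_{1}x_{2}x_{3}|^{2}|x|^{2}\quad \text{for }x\in \C^{3}.
\end{equation*}

\begin{proposition}
\label{propq}The polynomial $q$ is nonnegative and plurisubharmonic, and $q(cx)=|c|^{8}q(x)$ for $c\in \C $. On the planes $x_{1}=0$, $x_{2}=0$, $x_{3}=0$ it equals, respectively,
\begin{equation*}
|x_{2}^{4}+x_{3}^{4}|^{2},\qquad |x_{1}^{4}+x_{3}^{4}|^{2},\qquad |\lambda x_{1}^{4}+x_{2}^{4}|^{2}.
\end{equation*}
\end{proposition}

\textit{Proof.} The homogeneity and the three formulas are immediate. For the rest we may assume $x_{1}x_{2}x_{3}\neq 0$, by continuity. Let $x_{i},x_{j}$ be two coordinates of smallest modulus, and set $m=|x_{i}x_{j}|^{4}$. Then $|x_{1}x_{2}x_{3}x_{k}|^{2}\geq m$ for $k=1,2,3$. Together with (\ref{pair}) this gives $q(x)\geq -2m+48m\geq 0$.

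Write a tangent vector at $x$ as $(x_{1}a_{1},x_{2}a_{2},x_{3}a_{3})$, and set $\sigma =a_{1}+a_{2}+a_{3}$. The Levi form of $q$ on this vector is
\begin{equation*}
16\,H(x_{1}^{4}a_{1},x_{2}^{4}a_{2},x_{3}^{4}a_{3})+16\sum_{k=1}^{3}|x_{1}x_{2}x_{3}x_{k}|^{2}|\sigma +a_{k}|^{2}.
\end{equation*}
Since $\sum_{k}|\sigma +a_{k}|^{2}=5|\sigma |^{2}+|a|^{2}$, it follows from (\ref{pair}) that the Levi form is at least $-32m|a_{i}a_{j}|+16m|a|^{2}\geq 0$. $\blacksquare $

\medskip

Let $\e =(1,0,0)$, and for $x,y\in \C^{3}$ set
\begin{equation*}
Q(x,y)=q(x)+q(y)+|x-\e |^{2}|y-\e |^{2}.
\end{equation*}
Since $q(\e )=1$, there is $r_{0}>0$ such that $q\geq 1/2$ on the ball of radius $r_{0}$ about $\e $. Either one of $x,y$ lies in this ball, or the last term of $Q$ is at least $r_{0}^{4}$. Thus
\begin{equation}
Q\geq c_{\ast }:=\min (1/2,r_{0}^{4})>0\quad \text{on }\C^{3}\times \C^{3}.  \label{Qlow}
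\end{equation}

Next we pull $Q$ back to a space of dimension three. Fix affine linear functions $\ell _{0},\dots ,\ell _{6}$ of $X\in \C^{2}$ such that, among the lines $L_{i}=\{\ell _{i}=0\}$, no two are parallel and no three are concurrent. Let $\nu _{ij}=L_{i}\cap L_{j}$. We regard $L_{1},L_{2},L_{3}$ and $L_{4},L_{5},L_{6}$ as two triangles, and $L_{0}$ as a bridge from $L_{3}$ to $L_{6}$. Accordingly, the eight points
\begin{equation*}
\nu _{23},\ \nu _{13},\ \nu _{12},\ \nu _{03}\qquad \text{and}\qquad \nu _{56},\ \nu _{46},\ \nu _{45},\ \nu _{06}
\end{equation*}
will be called \emph{marked}. The polynomial $\beta _{ij}=\prod_{k\neq i,j}\ell _{k}$ vanishes on $L_{k}$ for $k\neq i,j$, and it is the only one of these polynomials that does not vanish at $\nu _{ij}$. Set
\begin{equation*}
\theta _{1}=\beta _{23}+\beta _{13}+\beta _{12}+\beta _{03},\quad \theta _{2}=\beta _{56}+\beta _{46}+\beta _{45}+\beta _{06},\quad \theta =\theta _{1}+\theta _{2}.
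\end{equation*}
Then $\theta \neq 0$ at the marked points. In particular, $\theta $ does not vanish identically on any $L_{i}$. For $Z=(X,\xi )\in \C^{2}\times \C $ with $\theta (X)\neq 0$ we define
\begin{eqnarray*}
x(Z) &=&\theta ^{-1}\big(\xi (\beta _{23}+\beta _{03})+\theta _{2},\ \xi \beta _{13},\ \xi \beta _{12}\big), \\
y(Z) &=&\theta ^{-1}\big(\xi (\beta _{56}+\beta _{06})+\theta _{1},\ \xi \beta _{46},\ \xi \beta _{45}\big),
\end{eqnarray*}
and we write $Q(Z)=Q(x(Z),y(Z))$. Interchanging the indices $1,2,3$ with $4,5,6$ interchanges $x$ and $y$.

\begin{lemma}
\label{lines}The following statements hold off the zeros of $\theta $.

i) For $j=1,2,3$ one has $(x,y)=(0,\e )$ on $L_{j}\times \{0\}$, and
\begin{equation*}
Q=1+|\xi |^{8}|u_{j}(X)|^{2}\quad \text{on }L_{j}\times \C ,
\end{equation*}
where $u_{j}$ is a rational function on $L_{j}$ with poles only at zeros of $\theta $. Moreover $u_{3}(\nu _{23})=u_{3}(\nu _{03})=\lambda $, while in all other cases $u_{j}(\nu )=1$ at a marked point $\nu \in L_{j}$. The symmetric statements hold for $j=4,5,6$.

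ii) $Q=2$ on $L_{0}\times \{1\}$.
\end{lemma}

\textit{Proof.} On $L_{1}\cup L_{2}\cup L_{3}$ the four summands of $\theta _{2}$ vanish. Hence $y=\e $ and $x=\xi \chi (X)$ there, with $\chi =\theta ^{-1}(\beta _{23}+\beta _{03},\beta _{13},\beta _{12})$. The component $\chi _{j}$ vanishes on $L_{j}$. By Proposition \ref{propq} we may take
\begin{equation*}
u_{1}=\chi _{2}^{4}+\chi _{3}^{4},\qquad u_{2}=\chi _{1}^{4}+\chi _{3}^{4},\qquad u_{3}=\lambda \chi _{1}^{4}+\chi _{2}^{4}.
\end{equation*}
Since $\chi $ equals $(1,0,0)$ at $\nu _{23}$ and $\nu _{03}$, $(0,1,0)$ at $\nu _{13}$, and $(0,0,1)$ at $\nu _{12}$, part i) follows. On $L_{0}$ only $\beta _{03}$ and $\beta _{06}$ survive, so $x=y=\e $ when $\xi =1$. This proves ii). $\blacksquare $

\medskip

\textbf{Remark.} Over either triangle the sublevel sets of $Q$ are disc bundles. The curves $\xi ^{4}u_{j}=const.$ provide a flat structure, and one circuit of the triangle multiplies $\xi ^{4}$ by $\lambda $ or $\overline{\lambda }$. This rotation does not change $Q$, but a holomorphic function of $\xi $ that is invariant under it is constant.

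\section{Estimations for bounded holomorphic functions}

Let $G=\theta \ell _{0}\ell _{1}\cdots \ell _{6}$. For $\eps \in \C \setminus \{0\}$ we consider the piece of surface
\begin{equation*}
\Sigma _{\eps }=\{Z=(X,\xi ):G(X)=\eps ,\ Q(Z)\leq 260,\ |Z|\leq |\eps |^{-1/2}\}.
\end{equation*}
Let $B_{i}\subset L_{i}$ be the finite set consisting of the zeros of $G/\ell _{i}$ on $L_{i}$ and, if $i\neq 0$, of the zeros of $u_{i}$. Fix vectors $\mathbf{n}_{i}$ such that $\ell _{i}(s+\sigma \mathbf{n}_{i})=\sigma $ for $s\in L_{i}$, and fix points $a_{1}\in L_{3}\setminus B_{3}$ and $a_{2}\in L_{6}\setminus B_{6}$. By the implicit function theorem there are holomorphic maps $A_{1}(\eps )\in a_{1}+\C \mathbf{n}_{3}$ and $A_{2}(\eps )\in a_{2}+\C \mathbf{n}_{6}$, defined near $\eps =0$, with $A_{k}(0)=a_{k}$ and $G(A_{k}(\eps ))=\eps $. Set $Z_{k}(\eps )=(A_{k}(\eps ),0)$. By Lemma \ref{lines}, as $\eps \rightarrow 0$,
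\begin{equation}
(x,y)(Z_{1}(\eps ))\rightarrow (0,\e )\quad \text{and}\quad (x,y)(Z_{2}(\eps ))\rightarrow (\e ,0).  \label{centers}
\end{equation}
In particular, $Z_{k}(\eps )\in \Sigma _{\eps }$ for small $\eps \neq 0$. The next estimate is the heart of the construction.

\begin{proposition}
\label{key}There is $\gamma _{0}>0$ with the following property. If $\eps \neq 0$ is sufficiently small, $h$ is holomorphic in a neighborhood of $\Sigma _{\eps }$, and $|h|\leq 1$ on $\Sigma _{\eps }$, then
\begin{equation*}
|h(Z_{1}(\eps ))-h(Z_{2}(\eps ))|\lesssim |\eps |^{\gamma _{0}}.
\end{equation*}
\end{proposition}

\textit{Proof.} We identify each $L_{i}$ with $\C $ by an affine isometry, and we set
\begin{equation*}
L_{i}(r)=\{s\in L_{i}:|s|<1/r,\ \dist (s,B_{i})>r\}.
\end{equation*}
We take $r=|\eps |^{\kappa }$, with a small fixed exponent $0<\kappa <1$.

\emph{Step 1: the curve $G=\eps $ near the lines.} There is a constant $k$ such that, for small $r$, the functions $G/\ell _{i}$, $\theta $ and (if $i\neq 0$) $u_{i}$ have modulus at least $r^{k}$ on $L_{i}(r)$. For $s\in L_{i}(r)$ and $|\sigma |\leq 1$ one has
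\begin{equation*}
G(s+\sigma \mathbf{n}_{i})=\sigma \,(G/\ell _{i})(s)+O(r^{-k'}|\sigma |^{2})
\end{equation*}
with another constant $k'$. If $\kappa $ is small enough, Rouch\'{e}'s theorem shows that the equation $G(s+\sigma \mathbf{n}_{i})=\eps $ has exactly one root with $|\sigma |<|\eps |^{1/2}$. This defines holomorphic maps
\begin{equation*}
\phi _{i}:L_{i}(r)\rightarrow \{G=\eps \},\qquad \phi _{i}(s)=s+O(|\eps |^{1/2}),
\end{equation*}
with $\phi _{3}(a_{1})=A_{1}(\eps )$ and $\phi _{6}(a_{2})=A_{2}(\eps )$.

The function $Q$ is a polynomial in $Z$, $1/\theta $ and their conjugates. Hence, for $|\xi |\leq 2r^{-k/4}$, its gradient on the segment from $(s,\xi )$ to $(\phi _{i}(s),\xi )$ is bounded by a fixed power of $1/r$. After decreasing $\kappa $, we therefore have $Q(\phi _{i}(s),\xi )=Q(s,\xi )+o(1)$ and $|(\phi _{i}(s),\xi )|\leq |\eps |^{-1/2}$ for these $s$ and $\xi $, uniformly as $\eps \rightarrow 0$. We now keep $\kappa $ fixed. Since $1+2^{8}<260$, Lemma \ref{lines} gives
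\begin{eqnarray}
(\phi _{j}(s),\xi ) &\in &\Sigma _{\eps }\quad \text{if }1\leq j\leq 6,\ s\in L_{j}(r),\ |\xi |^{4}|u_{j}(s)|\leq 16,  \label{side} \\
(\phi _{0}(s),1) &\in &\Sigma _{\eps }\quad \text{if }s\in L_{0}(r).  \label{bridge}
\end{eqnarray}

At a marked point $\nu =\nu _{ij}$ the functions $\sigma _{1}=\ell _{i}$ and $\sigma _{2}=G/\ell _{i}$ are local coordinates, and $Q(\nu ,\xi )=1+|\xi |^{8}$. Fix $\eta >0$ so small that $\{|\sigma _{1}|<\eta ,|\sigma _{2}|<\eta \}$ is a coordinate bidisc at $\nu $ on which $Q\leq 260$ for $|\xi |\leq 2$. The curve $G=\eps $ meets this bidisc in the annulus $W_{\nu }=\{\sigma _{1}\sigma _{2}=\eps \}$, and
\begin{equation}
W_{\nu }\times \{|\xi |\leq 2\}\subset \Sigma _{\eps }.  \label{neck}
\end{equation}

\emph{Step 2: two approximate Liouville theorems.} Let $\varphi $ be holomorphic with $|\varphi |\leq 1$.

\smallskip

(A) \emph{If $\varphi $ is defined on $L_{i}(r)$, there is a constant $c$ with $|c|\leq 1$ such that $\varphi =c+O(r^{1/2})$ on $L_{i}(r^{1/2})$.}

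(B) \emph{If $\varphi $ is defined on $W_{\nu }$, there is a constant $c$ such that $\varphi =c+O(r^{1/2})$ at the points within distance $O(r^{1/2})$ of $\nu $.}

\smallskip

For (A), express $\varphi (s)-\varphi (s')$ for $s,s'\in L_{i}(r^{1/2})$ by Cauchy's formula on $L_{i}(2r)$. The small circles contribute $O(r/r^{1/2})$, and the large circle contributes $O(r|s-s'|)$. For (B), write the Laurent series as $\varphi =c+\sum_{m\geq 1}(b_{m}\sigma _{1}^{m}+b_{m}'\sigma _{2}^{m})$, and note that $|b_{m}|,|b_{m}'|\leq \eta ^{-m}$.

\emph{Step 3: a circuit of the first triangle.} Expand $h(X,\xi )=\sum_{l\geq 0}h_{l}(X)\xi ^{l}$. Fix $l\geq 1$, and set $\psi =(2^{l}h_{l})^{4}$. By (\ref{side}), (\ref{neck}) and Cauchy's inequalities,
\begin{equation*}
|\psi \circ \phi _{j}|\leq |u_{j}|^{l}\ \text{ on }L_{j}(r)\qquad \text{and}\qquad |\psi |\leq 1\ \text{ on }W_{\nu }.
\end{equation*}
For $j=1,2,3$ let $c_{j}$ be the constant that (A) assigns to $(\psi \circ \phi _{j})/u_{j}^{l}$. Let $c_{\nu }$ be the constant that (B) assigns to $\psi $ on $W_{\nu }$; we write $c_{ij}$ for it when $\nu =\nu _{ij}$.

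If $\nu \in L_{j}$ is marked, choose $s\in L_{j}$ at distance $2r^{1/2}$ from $\nu $. Both (A) and (B) apply at the point $\phi _{j}(s)$. Furthermore, $u_{j}(s)=u_{j}(\nu )+O(r^{1/2})$ and $|u_{j}(\nu )|=1$, so that $u_{j}(s)^{l}=u_{j}(\nu )^{l}+O(2^{l}r^{1/2})$. It follows that
\begin{equation*}
c_{\nu }=u_{j}(\nu )^{l}c_{j}+O(2^{l}r^{1/2}).
\end{equation*}
Let $\approx $ denote equality up to $O(2^{l}r^{1/2})$. The values of $u_{j}(\nu )$ in Lemma \ref{lines} give
\begin{equation*}
c_{3}\approx c_{13}\approx c_{1}\approx c_{12}\approx c_{2}\approx c_{23}\approx \lambda ^{l}c_{3}\qquad \text{and}\qquad c_{03}\approx \lambda ^{l}c_{3}.
\end{equation*}
By (\ref{dioph}) we conclude that $c_{3}$ and $c_{03}$ are $O(10^{l}r^{1/2})$.

Now choose $s_{1}\in L_{0}$ at distance $2r^{1/2}$ from $\nu _{03}$, and set $X_{1}=\phi _{0}(s_{1})\in W_{\nu _{03}}$. By (B) we have $\psi (X_{1})=O(10^{l}r^{1/2})$, that is,
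\begin{equation*}
|h_{l}(X_{1})|\lesssim (10^{1/4}/2)^{l}\,r^{1/8}\quad \text{for all }l\geq 1.
\end{equation*}
Since $10^{1/4}<2$, summation over $l$ gives $h(X_{1},1)=h_{0}(X_{1})+O(r^{1/8})$. Applying (A) to $h_{0}\circ \phi _{3}$, and (B) to $h_{0}$ on $W_{\nu _{03}}$, we also obtain $h_{0}(X_{1})=h_{0}(A_{1}(\eps ))+O(r^{1/2})$. Therefore
\begin{equation*}
h(\phi _{0}(s_{1}),1)=h(Z_{1}(\eps ))+O(r^{1/8}).
\end{equation*}

\emph{Step 4: the bridge.} By symmetry, $h(\phi _{0}(s_{2}),1)=h(Z_{2}(\eps ))+O(r^{1/8})$ for a point $s_{2}\in L_{0}$ at distance $2r^{1/2}$ from $\nu _{06}$. By (\ref{bridge}) we may apply (A) to $s\mapsto h(\phi _{0}(s),1)$, so the values of this function at $s_{1}$ and $s_{2}$ differ by $O(r^{1/2})$. The proposition follows with $\gamma _{0}=\kappa /8$. $\blacksquare $

\section{The domain and the corona data}

Let $\alpha =c_{\ast }/20$. We divide the positively oriented circle $|\zeta -1|=1/2$ into the closed arcs $\Gamma _{1}$, where $\re \zeta \leq 1$, and $\Gamma _{2}$, where $\re \zeta \geq 1$. For $\sigma =\frac{1}{2}\exp (i\vartheta )$ one computes
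\begin{equation*}
|1\pm \sigma +\sigma ^{2}|^{2}=\tfrac{13}{16}\pm \tfrac{5}{4}\cos \vartheta +\cos ^{2}\vartheta ,
\end{equation*}
which is at most $13/16$ when $\pm \cos \vartheta \leq 0$. Taking $\sigma =\zeta -1$, we see that for a sufficiently large integer $K$ the polynomials
\begin{equation*}
p_{1}(\zeta )=\zeta (\zeta ^{2}-\zeta +1)^{K},\qquad p_{2}(\zeta )=\zeta (\zeta ^{2}-3\zeta +3)^{K}
\end{equation*}
satisfy
\begin{equation}
p_{k}(0)=0,\qquad p_{k}(1)=1,\qquad |p_{k}|^{8}\leq \alpha /4\ \text{ on }\Gamma _{k}.  \label{pk}
\end{equation}

Fix $n\geq 4$, and denote the points of $\C^{n}$ by $(w,z,z')\in \C \times \C^{3}\times \C^{n-4}$. For $w\neq 1$ we set
\begin{equation*}
t=1-w,\qquad Z=(X,\xi )=z/t,\qquad b=G(X)/t.
\end{equation*}
We regard $x=x(Z)$ and $y=y(Z)$ as functions of $(w,z)$. Since $\theta $ divides $G$, the function $b$ and the components of $bx$ and $by$ are polynomials in $z$ and $1/t$. Since $p_{k}(0)=0$, the function
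\begin{equation*}
\Theta =q\big(p_{2}(b)\,x\big)+q\big(p_{1}(b)\,y\big)+|bx-b\e |^{2}|by-b\e |^{2}
\end{equation*}
is defined wherever $w\neq 1$. By the homogeneity of $q$ and by (\ref{Qlow}),
\begin{eqnarray}
\Theta &\geq &c_{\ast }\min \big(|p_{1}(b)|^{8},|p_{2}(b)|^{8},|b|^{4}\big),  \label{low} \\
\Theta &\leq &Q(Z)\max \big(|p_{1}(b)|^{8},|p_{2}(b)|^{8},|b|^{4}\big)\quad \text{if }\theta (X)\neq 0.  \label{up}
\end{eqnarray}
(If $\theta (X)=0$, then $b=0$ and (\ref{low}) is trivial.) The minimum in (\ref{low}) equals $1$ at $b=1$ and exceeds $|b|$ for large $|b|$. Hence there is $c_{1}>0$ such that
\begin{equation}
|b|\lesssim 1+\Theta ,\qquad \text{and}\qquad |b-1|\geq c_{1}\ \text{ whenever }\Theta \leq c_{\ast }/2.  \label{bbounds}
\end{equation}

Choose an integer $M\geq 1$ so large that $t^{M}p_{2}(b)x$, $t^{M}p_{1}(b)y$ and $t^{4M}(bx-b\e )\otimes (by-b\e )$ are polynomials in $(t,z)$ which vanish for $t=0$. By Proposition \ref{propq},
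\begin{equation*}
P=|t|^{8M}\Theta
\end{equation*}
extends to a nonnegative plurisubharmonic polynomial on $\C^{n}$. With $N=8M+1$ and a small constant $\mu >0$ we define
\begin{equation*}
\rho =|w|^{2}-1+\mu P+\big(|1-w|^{2}+|z|^{2}\big)^{N}+|z'|^{2},\qquad D=\{\rho <0\}.
\end{equation*}

\begin{proposition}
\label{domain}If $\mu $ is sufficiently small, then $D$ is a bounded starlike domain and $d\rho \neq 0$ on $bD$. The polynomial $\rho $ is plurisubharmonic, and it is strictly plurisubharmonic at every point of $\overline{D}$ other than $(1,0,0)$. On $D$ one has $|w|<1$ and
\begin{equation}
\mu |t|^{8M}\Theta <1-|w|^{2}.  \label{inD}
\end{equation}
\end{proposition}

\textit{Proof.} The function $\rho _{0}=\rho -\mu P$ is convex. The set $\{\rho _{0}\leq 0\}$ is compact and contains $\{\rho \leq 0\}$, and $\rho _{0}<0$ at $\mathbf{p}_{0}=(1/2,0,0)$. By convexity, the derivative of $\rho _{0}$ at a point $\mathbf{p}$ in the direction $\mathbf{p}-\mathbf{p}_{0}$ is at least $\rho _{0}(\mathbf{p})-\rho _{0}(\mathbf{p}_{0})$. If $\rho (\mathbf{p})=0$, the corresponding derivative of $\rho $ is therefore at least $|\rho _{0}(\mathbf{p}_{0})|-O(\mu )$. For small $\mu $ this is positive and $\rho (\mathbf{p}_{0})<0$. Thus each ray from $\mathbf{p}_{0}$ meets $\{\rho =0\}$ exactly once, and transversally.

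The function $(|t|^{2}+|z|^{2})^{N}+|z'|^{2}$ is strictly plurisubharmonic where $(t,z)\neq 0$, and the only point of $\overline{D}$ with $t=0$ is $(1,0,0)$. The last assertion is clear from the definition of $\rho $. $\blacksquare $

\medskip

We fix such a $\mu $. A compact real analytic hypersurface contains no germs of complex curves, and hence is of finite type ([DF78], [Da82]). Properties a) and b) are thus established.

The corona data will be concentrated at a sequence of points that approach $w=1$ tangentially. Set
\begin{equation*}
\tau _{j}=\exp (i2^{-j}),\qquad t_{j}=1-\tau _{j},\qquad d_{j}=\tfrac{\mu }{2}|t_{j}|^{8M},
\end{equation*}
and introduce the rescaled variables $\omega _{j}$ by $w=\tau _{j}(1-d_{j}\omega _{j})$. Then
\begin{equation}
t=t_{j}+\tau _{j}d_{j}\omega _{j},\qquad 1-|w|^{2}=2d_{j}\re \omega _{j}-d_{j}^{2}|\omega _{j}|^{2}.  \label{scale}
\end{equation}
In particular, $\re \omega _{j}>0$ when $|w|<1$, and $t/t_{j}\rightarrow 1$ as $j\rightarrow \infty $, uniformly for bounded $\omega _{j}$. For a large integer $j_{0}$ we define
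\begin{equation*}
E_{j}(w)=\Big(\frac{t}{t_{j}}\Big)^{8M}\Big(\frac{2\alpha }{\omega _{j}+\alpha }\Big)^{8M+2},\qquad E=\sum_{j\geq j_{0}}E_{j},
\end{equation*}
and finally
\begin{equation*}
g_{1}=(b-1)E,\qquad g_{2}=1-E.
\end{equation*}

\begin{proposition}
\label{data}If $j_{0}$ is sufficiently large, then $g_{1},g_{2}\in H^{\infty }(D)$, and $|g_{1}|+|g_{2}|\geq c>0$ on $D$. Furthermore, there are numbers $\omega _{j}^{\ast }\rightarrow \alpha $ such that $E=1$ at $w=\tau _{j}(1-d_{j}\omega _{j}^{\ast })$ for all large $j$.
\end{proposition}

\textit{Proof.} For $|w|<1$ one has $|t/t_{j}|\lesssim 1+|\omega _{j}|\lesssim |\omega _{j}+\alpha |$, and so $|E_{j}|\lesssim (1+|\omega _{j}|)^{-2}$. On $D$, (\ref{inD}) and (\ref{scale}) give
\begin{equation}
\Theta \leq |t_{j}/t|^{8M}\re \omega _{j}.  \label{depth}
\end{equation}
Hence $(1+\Theta )|E_{j}|\lesssim (1+|\omega _{j}|)^{-1}$ on $D$.

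The discs $U_{j}=\{|w-\tau _{j}|<2^{-j-3}\}$ are pairwise disjoint, and outside $U_{j}$ one has $|\omega _{j}|\geq 2^{-j-3}/d_{j}\gtrsim 2^{j}$. Thus $|E_{j}|\lesssim 2^{-j}$ for $|w|<1$, $w\notin U_{j}$, and the same bound holds for $(1+\Theta )|E_{j}|$ at the corresponding points of $D$. It follows that the series for $E$ converges locally uniformly in the unit disc, and that $(1+\Theta )|E|$ is bounded on $D$. By (\ref{bbounds}), $g_{1}$ and $g_{2}$ are bounded.

Choose $j_{0}$ so large that the terms with $w\notin U_{j}$ contribute less than $1/4$ to $E$. Consider a point of $D$ at which $|g_{2}|<1/2$. There $|E|>1/2$, so that $|E_{j}|>1/4$ for some $j\geq j_{0}$. This forces $|\omega _{j}|\lesssim 1$. If $j_{0}$ is large enough, $|t/t_{j}|^{8M}$ then lies between $9/10$ and $10/9$. It follows that $|2\alpha /(\omega _{j}+\alpha )|\geq 1/5$, and hence $\re \omega _{j}\leq 9\alpha $. Now (\ref{depth}) gives $\Theta \leq 10\alpha =c_{\ast }/2$, and (\ref{bbounds}) gives $|g_{1}|\geq c_{1}/2$. This proves the lower bound.

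Finally, let $w=\tau _{j}(1-d_{j}\omega )$, with $\omega $ in a compact subset of the right half plane. As $j\rightarrow \infty $, this point lies in $U_{j}$ and tends to $1$. For $k\neq j$ the terms $E_{k}(w)$ are $O(2^{-k})$, and each of them tends to $E_{k}(1)=0$. Therefore $E(w)$ converges uniformly to $(2\alpha /(\omega +\alpha ))^{8M+2}$. This function is not constant and equals $1$ at $\omega =\alpha $, so Hurwitz's theorem provides the points $\omega _{j}^{\ast }$. $\blacksquare $

\section{Growth of the solutions}

We now come to the main result.

\begin{theorem}
\label{main}Let $n\geq 4$, and let $D\subset \C^{n}$ and $g_{1},g_{2}\in H^{\infty }(D)$ be as constructed in section 4. There are positive constants $\gamma $, $c$ and $\delta _{0}$ such that all holomorphic functions $f_{1},f_{2}$ on $D$ with $g_{1}f_{1}+g_{2}f_{2}=1$ satisfy
\begin{equation*}
\max_{\{\rho \leq -\delta \}}|f_{1}|\geq c\,\delta ^{-\gamma }\quad \text{for }0<\delta <\delta _{0}.
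\end{equation*}
In particular, the corona theorem fails on $D$.
\end{theorem}

We first locate the points at which $f_{1}$ will be tested. Let $m_{\ast }$ be the largest value taken by $|p_{1}(\zeta )|^{8}$, $|p_{2}(\zeta )|^{8}$ or $|\zeta |^{4}$ on the disc $|\zeta -1|\leq 1/2$. Set
\begin{equation*}
T=260\,m_{\ast }+3,\qquad \Delta =\{\omega \in \C :|\omega -T|<T-\alpha /2\}.
\end{equation*}
The disc $\Delta $ contains $\alpha $, and $\re \omega >\alpha /2$ on $\Delta $. Given $j$ and $\omega \in \Delta $, we write $w=\tau _{j}(1-d_{j}\omega )$ and $t=1-w$. Note that if $Z=(X,\xi )$ satisfies $G(X)=t\zeta $, then the function $b$ takes the value $\zeta $ at the point $(w,tZ,0)$.

\begin{lemma}
\label{points}Let $\delta _{j}=\alpha d_{j}/4$. For all sufficiently large $j$ one has $\rho (w,tZ,0)\leq -\delta _{j}$ in each of the following cases:

i) $\omega \in \Delta $, $\zeta \in \Gamma _{k}$, and $Z=Z_{k}(t\zeta )$, where $k=1$ or $2$;

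ii) $|\omega -T|\leq 1$, $|\zeta -1|\leq 1/2$, and $Z\in \Sigma _{t\zeta }$.
\end{lemma}

\textit{Proof.} In case i), (\ref{centers}) and (\ref{pk}) give $\Theta =|p_{k}(\zeta )|^{8}+o(1)\leq \alpha /4+o(1)$ as $j\rightarrow \infty $. In case ii), (\ref{up}) gives $\Theta \leq 260\,m_{\ast }$. In both cases $|Z|\lesssim |t|^{-1/2}$, so that
\begin{equation*}
(|t|^{2}+|tZ|^{2})^{N}\lesssim |t|^{8M+1}=o(d_{j}).
\end{equation*}
Since $\mu |t|^{8M}=2d_{j}(1+o(1))$, it follows from (\ref{scale}) that
\begin{equation*}
\rho (w,tZ,0)=2d_{j}\big(-\re \omega +\Theta +o(1)\big),
\end{equation*}
uniformly in all the variables. The expression in parentheses is at most $-\alpha /4+o(1)$ in case i), and at most $-2+o(1)$ in case ii). $\blacksquare $

\medskip

\textit{Proof of the theorem.} Fix a large $j$, and let $S$ be the maximum of $|f_{1}|$ on the compact set $\{\rho \leq -\delta _{j}\}$. For $k=1,2$ set
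\begin{equation*}
F_{k}(\zeta ,\omega )=f_{1}\big(w,\,tZ_{k}(t\zeta ),\,0\big),
\end{equation*}
and consider
\begin{equation*}
I(\omega )=\int_{\Gamma _{1}}F_{1}(\zeta ,\omega )\,d\zeta +\int_{\Gamma _{2}}F_{2}(\zeta ,\omega )\,d\zeta .
\end{equation*}
By Lemma \ref{points} i), the function $I$ is holomorphic on $\Delta $, and $|I|\leq \pi S$ there.

Suppose that $|\omega -T|\leq 1$. By Lemma \ref{points} ii), the function $F_{1}(\cdot ,\omega )$ is holomorphic near the closed disc $|\zeta -1|\leq 1/2$, so its integral over $\Gamma _{1}\cup \Gamma _{2}$ vanishes. Moreover, for each $\zeta $ in this disc the function $Z\mapsto f_{1}(w,tZ,0)$ is holomorphic near $\Sigma _{t\zeta }$ and bounded by $S$ on $\Sigma _{t\zeta }$. Proposition \ref{key}, with $\eps =t\zeta $, shows that $|F_{2}-F_{1}|\lesssim S|t_{j}|^{\gamma _{0}}$. Therefore
\begin{equation*}
|I(\omega )|=\Big|\int_{\Gamma _{2}}(F_{2}-F_{1})\,d\zeta \Big|\lesssim S|t_{j}|^{\gamma _{0}}\quad \text{for }|\omega -T|\leq 1.
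\end{equation*}
The points $\omega _{j}^{\ast }$ of Proposition \ref{data} stay in a fixed compact subset of $\Delta $. By Hadamard's three circles theorem there is $\gamma _{1}>0$, independent of $j$ and $f_{1}$, such that
\begin{equation*}
|I(\omega _{j}^{\ast })|\lesssim S|t_{j}|^{\gamma _{1}}.
\end{equation*}

On the other hand, for $\omega =\omega _{j}^{\ast }$ one has $E=1$, so that $g_{2}=0$ and $g_{1}=b-1$. The equation $g_{1}f_{1}+g_{2}f_{2}=1$ then gives $F_{k}(\zeta ,\omega _{j}^{\ast })=1/(\zeta -1)$ on $\Gamma _{k}$, and hence
\begin{equation*}
I(\omega _{j}^{\ast })=2\pi i.
\end{equation*}
We conclude that $S\gtrsim |t_{j}|^{-\gamma _{1}}\gtrsim \delta _{j}^{-\gamma }$, where $\gamma =\gamma _{1}/(8M)$. Since $\delta _{j+1}/\delta _{j}\rightarrow 2^{-8M}$, and since the maximum in the theorem increases as $\delta $ decreases, the estimate follows for all small $\delta $. $\blacksquare $

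\begin{corollary}
\label{cor}The domain $D$ is not dense in the maximal ideal space of $H^{\infty }(D)$. For $p>2n/\gamma $ the equation $g_{1}f_{1}+g_{2}f_{2}=1$ has no holomorphic solution with $f_{1}\in L^{p}(D)$. In particular, it has no solution in $H^{p}(D)$ for such $p$, and none in BMOA.
\end{corollary}

\textit{Proof.} By the theorem, $g_{1}$ and $g_{2}$ lie in a common maximal ideal. By Proposition \ref{data}, this ideal is not in the closure of $D$. Points with $\rho \leq -\delta $ have distance $\gtrsim \delta $ from $bD$, so the mean value inequality gives $|f_{1}|\lesssim \delta ^{-2n/p}\Vert f_{1}\Vert _{L^{p}(D)}$ at such points. This contradicts the theorem when $p>2n/\gamma $. Finally, $BMOA\subset H^{p}(D)\subset L^{p}(D)$ for $p<\infty $. $\blacksquare $

\section{Concluding remarks}

The result limits what integral kernels can achieve on domains of finite type. Set $\varphi _{k}=\overline{g_{k}}/(|g_{1}|^{2}+|g_{2}|^{2})$. If
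\begin{equation*}
\overline{\partial }u=\varphi _{1}\overline{\partial }\varphi _{2}-\varphi _{2}\overline{\partial }\varphi _{1},
\end{equation*}
then $f_{1}=\varphi _{1}+ug_{2}$ and $f_{2}=\varphi _{2}-ug_{1}$ are holomorphic and solve (\ref{bezout}). By Corollary \ref{cor}, this particular Cauchy-Riemann equation has no solution in $L^{p}(D)$ for large $p$. So no solution operator on $D$ can satisfy the estimates that lead to the $H^{p}$ corona theorems in the strictly pseudoconvex case. The obstruction sits at a single point: $g_{1}$ and $g_{2}$ are holomorphic in a neighborhood of $\overline{D}\setminus \{(1,0,0)\}$. Some discontinuity is unavoidable, since M. Hakim and Sibony [HS80] proved the corona theorem for data that are continuous on $\overline{D}$.

The construction uses four dimensions: two for the lines, one for the rotated variable $\xi $, and one for the normal direction. It does not decide the corona problem for domains of finite type in $\C^{2}$ or $\C^{3}$. Nor does it apply to strictly pseudoconvex domains, because it depends on the degeneration of the Levi form at $(1,0,0)$. We have made no attempt to optimize $\gamma $. Since $L^{2}$ solutions always exist, it would be interesting to know whether, for every $p>2$, there is an example with real analytic boundary and without $L^{p}$ solutions.

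\section*{References}

\noindent Am91\qquad Amar, E.: On the corona problem. \textit{J. Geom. Anal.} \textbf{1} (1991), 291--305.

\noindent An94\qquad Andersson, M.: The $H^{2}$ corona problem and $\overline{\partial }_{b}$ in weakly pseudoconvex domains. \textit{Trans. Amer. Math. Soc.} \textbf{342} (1994), 241--255.

\noindent AC94\qquad Andersson, M., and Carlsson, H.: Wolff type estimates and the $H^{p}$ corona problem in strictly pseudoconvex domains. \textit{Ark. Mat.} \textbf{32} (1994), 255--276.

\noindent Ca62\qquad Carleson, L.: Interpolations by bounded analytic functions and the corona problem. \textit{Ann. Math.} \textbf{76} (1962), 547--559.

\noindent Ca87\qquad Catlin, D.: Subelliptic estimates for the $\overline{\partial }$-Neumann problem on pseudoconvex domains. \textit{Ann. Math.} \textbf{126} (1987), 131--191.

\noindent Da82\qquad D'Angelo, J. P.: Real hypersurfaces, orders of contact, and applications. \textit{Ann. Math.} \textbf{115} (1982), 615--637.

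\noindent DF78\qquad Diederich, K., and Fornaess, J. E.: Pseudoconvex domains with real-analytic boundary. \textit{Ann. Math.} \textbf{107} (1978), 371--384.

\noindent Du26\qquad Du, Y.-H.: Failure of bounded $\overline{\partial }$-solvability on pseudoconvex domains of finite type. \textit{arXiv:2611.03127} (2026).

\noindent FS93\qquad Fornaess, J. E., and Sibony, N.: Smooth pseudoconvex domains in $\C^{2}$ for which the corona theorem and $L^{p}$ estimates for $\overline{\partial }$ fail. \textit{Complex Analysis and Geometry}, Plenum Press, New York 1993, 209--222.

\noindent Gr63\qquad Grauert, H.: Bemerkenswerte pseudokonvexe Mannigfaltigkeiten. \textit{Math. Z.} \textbf{81} (1963), 377--391.

\noindent HS80\qquad Hakim, M., and Sibony, N.: Spectre de $A(\overline{\Omega })$ pour les domaines born\'{e}s faiblement pseudoconvexes r\'{e}guliers. \textit{J. Funct. Anal.} \textbf{37} (1980), 127--135.

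\noindent Ra86\qquad Range, R. M.: \textit{Holomorphic Functions and Integral Representations in Several Complex Variables.} Springer Verlag, New York 1986.

\noindent Ra12\qquad Range, R. M.: An integral kernel for weakly pseudoconvex domains. \textit{arXiv:1202.0251} (2012).

\noindent Si75\qquad Sibony, N.: Prolongement des fonctions holomorphes born\'{e}es et m\'{e}trique de Carath\'{e}odory. \textit{Invent. Math.} \textbf{29} (1975), 205--230.

\noindent Si87\qquad Sibony, N.: Probl\`{e}me de la couronne pour des domaines pseudoconvexes \`{a} bord lisse. \textit{Ann. Math.} \textbf{126} (1987), 675--682.

\noindent Sk72\qquad Skoda, H.: Application des techniques $L^{2}$ \`{a} la th\'{e}orie des id\'{e}aux d'une alg\`{e}bre de fonctions holomorphes avec poids. \textit{Ann. Sci. \'{E}cole Norm. Sup.} \textbf{5} (1972), 545--579.

\noindent Va77\qquad Varopoulos, N. Th.: BMO functions and the $\overline{\partial }$-equation. \textit{Pacific J. Math.} \textbf{71} (1977), 221--273.

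\noindent Xi26\qquad Xing, X.: The $H^{p}$-Corona theorem on bounded pseudoconvex domains with $C^{2}$ boundary. \textit{arXiv:2611.30323} (2026).

\end{document}
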